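\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern, mathtools, amssymb, amsthm, fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb{C}}
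\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\LRS}{L_p^{\mathrm{RS}}}
\newcommand{\LAd}{L_p^{\mathrm{Ad}}}
\newcommand{\kmin}{k_{\min}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{On the factorisation of the \texorpdfstring{$p$}{p}-adic Rankin--Selberg \texorpdfstring{$L$}{L}-function over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

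\begin{abstract}
Let $F$ be a totally real field, and $p$ an odd prime unramified in $F$ for which Leopoldt's conjecture holds; for instance, $F$ may be any real abelian field. We prove that the $p$-adic Rankin--Selberg $L$-function of a finite-slope family of Hilbert cusp forms with itself, twisted by a Hecke character, is the product of a Deligne--Ribet $p$-adic $L$-function and a $p$-adic symmetric square $L$-function. At any tame level, the latter satisfies a functional equation and is analytic outside the exceptional CM case.

For $F=\Q$ the factorisation is due to Dasgupta and to Arlandini--Loeffler, who use Beilinson--Flach elements. Our proof uses no motivic cohomology, and instead compares a complex and a $p$-adic trace formula.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the results}

Let $F$ be a totally real field of degree $d$, and let $\Pi$ be the automorphic representation generated by a Hilbert newform over $F$. Let $\chi$ be a finite-order Hecke character of $F$ which is totally even or totally odd. A comparison of Euler factors gives
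\begin{equation}\label{eq:complex}
 L(\Pi\times\Pi^\vee\otimes\chi,s)=L(\Ad\Pi\otimes\chi,s)\,L(\chi,s).
\end{equation}
If $\chi$ is the nebentypus of $\Pi$, then up to a shift in $s$ this is the splitting of the tensor square into the symmetric square and the determinant.

The left side of \eqref{eq:complex} has no critical values, so a $p$-adic analogue cannot be checked by interpolation. For $F=\Q$, such an analogue was proved by Dasgupta \cite{Das} for ordinary forms, and by Arlandini and Loeffler \cite{AL} for Coleman families. The symmetric square $p$-adic $L$-function of \cite{AL} is only shown there to be meromorphic, and its interpolation formula is conditional on the non-vanishing of a Kubota--Leopoldt value. The functional equation, and the interpolation in one half of the weight space, also require the nebentypus and its square to be primitive. Both papers follow Gross \cite{Gro} in comparing two motivic classes, here a Beilinson--Flach element and a cyclotomic element. No such classes are known over a general totally real field, an obstacle noted in the introduction of \cite{RosH}.

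We shall prove the factorisation over $F$, in finite slope and at any tame level. Throughout, $p$ is an odd prime at which $F$, $\Pi$ and $\chi$ are unramified. The main theorems assume
\[
 \text{\textbf{(Leo)}\quad Leopoldt's conjecture holds for $F$ and $p$.}
\]
By Brumer's theorem \cite{Bru}, they are unconditional when $F/\Q$ is abelian.

Suppose that $\Pi$ has a noble refinement at $p$ (Definition~\ref{def:noble}). For an elliptic modular form of weight $k$ this means that $\alpha\ne\beta$ and $v_p(\alpha)<k-1$. Then $\Pi$ lies in a Coleman family over a polydisc $U$ of dimension $d+1$. At a Zariski-dense set of \emph{noble weights} $k=(k_\sigma)$, the family specialises to representations $\Pi_k$ with noble refinements $(\alpha_\pp,\beta_\pp)_{\pp\mid p}$. Away from $p$ we allow arbitrary test data: a vector $\ff$ in the family, a linear form $\eta$ on the family, and a Schwartz function $\Phi$. These define a Rankin--Selberg integral
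\begin{equation}\label{eq:R}
 \cR_k(s)=Z_k(s)\prod_\sigma\frac{\Gamma(s)\Gamma(s+k_\sigma-1)}{\pi^{s}(4\pi)^{s+k_\sigma-1}}\cdot\frac{L(\Ad\Pi_k\otimes\chi,s)\,L(\chi,s)}{\Omega_k}.
\end{equation}
Here $\Omega_k$ is the Petersson norm of the newform, and $Z_k(s)$ is the product of the normalised local integrals at the bad primes. The same data define an analytic function $\LRS(k,w,s)$ interpolating the critical values of $\Pi_{k-w}\times\Pi_k^\vee\otimes\chi$ (Proposition~\ref{prop:RS}), where $s$ runs over the space $\cW$ of $p$-adic characters of $\Z_p^\times$.

For a prime $v$ of norm $q_v$, put
\[
 X_v=\chi(v)q_v^{-s},\qquad X_v^*=\chi(v)^{-1}q_v^{s-1},\qquad r_v=\beta_v/\alpha_v .
\]
Let $\cW_\chi$ be the half of $\cW$ on which $s(-1)=-\chi_\sigma(-1)$, and let $\kmin=\min_\sigma k_\sigma$. The critical integers for $\Ad\Pi_k\otimes\chi$ are those in $[1,\kmin-1]$ which lie in $\cW_\chi$, together with their images under $s\mapsto1-s$.

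\begin{thmintro}[The symmetric square $p$-adic $L$-function]\label{thmA}
 Assume \textup{(Leo)}. There is a unique meromorphic function $\LAd$ on $U\times\cW$ such that, for every noble weight $k$ and every critical integer $s\notin\{2-\kmin,0,1,\kmin-1\}$,
 \[
  \LAd(k,s)=\frac1{2^d}\prod_{\pp\mid p}\frac{(1-r_\pp X_\pp)(1-r_\pp X_\pp^*)}{(1-r_\pp)(1-r_\pp/q_\pp)}\times
  \begin{dcases}
   \prod_{\pp\mid p}(1-X_\pp^*)\cdot\frac{\cR_k(s)}{L(\chi,s)}&\text{if }s>0,\\
   \prod_{\pp\mid p}(1-X_\pp)\cdot\frac{\cR_k(s)}{L(\chi^{-1},1-s)}&\text{if }s<0.
  \end{dcases}
 \]
 This function is analytic, unless $\chi$ cuts out a CM extension of $F$ by which the family has complex multiplication. In that case it has at most simple poles along $s=0$ and $s=1$.
\end{thmintro}

By \eqref{eq:R} and the functional equation of $L(\chi,s)$, the right side is in both cases an explicit multiple of $Z_k(s)L(\Ad\Pi_k\otimes\chi,s)/\Omega_k$. The exceptional CM case is the one in which this complex $L$-function has a pole.

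\begin{thmintro}[Factorisation formula]\label{thmB}
 Assume \textup{(Leo)}, and let $L_p(\chi,s)$ be the Deligne--Ribet $p$-adic $L$-function, normalised as in \S\ref{sec:DR}. Then on $U\times\cW$ we have
 \[
  \LRS(k,0,s)=\LAd(k,s)\cdot L_p(\chi,s).
 \]
\end{thmintro}

\begin{thmintro}[Functional equation]\label{thmC}
 Assume \textup{(Leo)}, and let $\Phi^\vee$ be the symplectic Fourier transform of $\Phi$. Then $\LAd(\Phi,\chi;k,s)=\LAd(\Phi^\vee,\chi^{-1};k,1-s)$.
\end{thmintro}

The main new statement is Theorem~\ref{thmB} for $F\ne\Q$. We know of no earlier proof of it even for ordinary families, where the two sides were constructed by Hida \cite{Hid} and by Wu and Rosso (see \cite{RosH}). For $F=\Q$ we obtain the analyticity of the function of \cite{AL}, and we remove the non-vanishing and primitivity hypotheses in the range of Theorem~\ref{thmA}; see \S\ref{sec:Q}. Over $\Q$, finite-slope symmetric square $p$-adic $L$-functions have also been constructed directly: in families by Rosso \cite{RosF}, who studies their holomorphy too, and in a fixed weight by Dimitrakopoulou and Rockwood \cite{DiR} as a case of $\GL_3$.

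Two limitations should be stated. We expect the theorems to hold without (Leo), but we have not been able to prove this. Also, we do not prove the interpolation formula at the four integers excluded in Theorem~\ref{thmA}, although Theorems~\ref{thmB} and \ref{thmC} hold there.

\subsection{Strategy of the proof}

A Rankin--Selberg integral of a form against itself is a diagonal matrix entry of the operator ``multiply by an Eisenstein series of weight $0$ and project''. It can therefore be recovered from the traces of this operator composed with Hecke operators. We compute these traces twice.
\begin{itemize}
 \item On classical forms, with the real-analytic Eisenstein series, we use the method of Zagier \cite{Zag} and Jacquet--Zagier \cite{JZ}. At a critical $s$ the trace is a finite weighted sum of values of the Eisenstein series at CM points.
 \item On overconvergent forms, with the $p$-adic Eisenstein series, we use a fixed-point formula of the type of Reich and Monsky \cite{Mon}. We need it for differential operators; a complex analogue is in \cite{FT}. The trace is a sum over ordinary CM points, with the same weights.
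\end{itemize}
It then suffices to show that the ratio of the $p$-adic and complex sums over an orbit of CM points is $L_p(\chi,s)/L(\chi,s)$, up to a factor independent of the orbit. For $F=\Q$ this is Gross's theorem \cite{Gro}. We prove it in \S\ref{sec:CM} by applying Shimizu's theta lift \cite{Shi} to a product of two Eisenstein series whose weight tends $p$-adically to $1$. Under (Leo) the constant term of the lift dominates its $q$-expansion, so the lift is nearly constant on the ordinary locus.

The pole of the $p$-adic zeta function is used in a similar way in \cite{DDP}. Behind the argument lies the meeting of CM and Eisenstein families in weight one, which is studied over $\Q$ in \cite{BDP}; see \cite{PR} and the references there for its relation to Gross's formula.

\section{Eisenstein series and local factors}

\subsection{Notation and preliminaries}

We fix an isomorphism $\C\cong\C_p$. Limits of sequences, bounds and the symbol $o(1)$ are $p$-adic, except where the convergence of an archimedean sum or integral is being discussed.

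Let $I$ be the set of real embeddings of $F$, and $\HH\subset\C^I$ the product of upper half-planes. For $z\in\C^I$ put $\N(z)=\prod z_\sigma$, $z^k=\prod z_\sigma^{k_\sigma}$ and $\ee(z)=\exp(2\pi i\sum z_\sigma)$. We write $\cO$ for the integers of $F$, $\cO_p=\cO\otimes\Z_p$ and $\cO_{(p)}=F\cap\cO_p$. We write $\Nm$ for the absolute norm of ideals, $h_F$ for the class number, and $\A_f$ for the finite ad\`eles of $F$. Additive measures are self-dual, and $\vol(\hat\cO^\times)=1$. At $p$, every Schwartz function is the characteristic function of the standard lattice. For $v\in F^2$ put $v(z)=v_1z+v_2$.

Let $G=\GL_2$. A weight is a pair $(k,\nu)\in\Z^I\times\Z^I$ with $k-2\nu$ parallel; we often omit $\nu$, and we identify integers with parallel elements. A form of this weight is a function on $\HH\times G(\A_f)$ with
\[
 f(\gamma z,\gamma g)=j(\gamma,z)^k\det(\gamma)^{-\nu}f(z,g)\qquad(\gamma\in G(F)^+).
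\]
Tame levels $\cK^p$ are taken neat, and $\Iw\subset G(\cO_p)$ is the Iwahori subgroup. The \emph{$q$-expansion} of $f$ is the collection of its Fourier coefficients $a_\xi(f,g)$ for $g\in G(\A_f^p)$, and $\|f\|=\sup|a_\xi(f,g)|_p$. For a nearly holomorphic form we keep only the terms of degree $0$ in the $1/\im z_\sigma$. The Maass--Shimura operator $\delta_\sigma$ then acts on $q$-expansions as $\theta_\sigma\colon a_\xi\mapsto\xi_\sigma a_\xi$. We use the same notation, with the expansion at $\infty$, for forms on congruence subgroups of $\SL_2(F)$ of level prime to $p$.

We fix a lift $H$ of a power of the Hasse invariant. It has weight $(w_0,0)$ and level prime to $p$, and $\|H-1\|<1$. We use the following facts \cite{Kat,Cha}.
\begin{enumerate}[(Q1)]
 \item In level prime to $p$, the forms with $\|f\|\le1$ are the integral sections. In particular $\SL_2(\cO_{(p)})$ acts isometrically. The integral forms of parallel weight form a finitely generated graded algebra.
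 \item At an ordinary CM point the Hodge and unit-root splittings agree. Thus, for $f$ nearly holomorphic of weight $(w,0)$ with $w_0\mid w$, the value of $f/H^{w/w_0}$ there is that of the $p$-adic modular function with the same $q$-expansion. In particular its absolute value is at most $\|f\|$.
\end{enumerate}

Let $U_\pp$ be $\prod_{\sigma\mid\pp}p^{\nu_\sigma-1}$ times the double coset of $\diag(p,1)$ at $\pp$, and let $U_p=\prod_\pp U_\pp$. These operators and the tame Hecke operators act boundedly on $q$-expansions. We have $a_\xi(U_pf,g)=a_{p\xi}(f,\diag(p,1)^{-1}g)$, and hence, for a multi-index $m$,
\begin{equation}\label{eq:Utheta}
 \|U_p^n\theta^mf\|\le p^{-n|m|}\|f\|.
\end{equation}

\subsection{Eisenstein series}

Let $\Phi$ be a Schwartz function on $\A_f^2$. We take $\cK^p$ small enough to fix $\Phi$ and $\chi\circ\det$. A prime $v\nmid p$ is \emph{good} if $\cK_v=G(\cO_v)$, $\Phi_v$ is standard and $v$ is unramified over $\Q$. Put $C_\infty(a)=((a-1)!/(-2\pi i)^a)^d$. For integers $a\ge1$ and $w$, with $w$ even and $2a-w>2$, define
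\begin{multline*}
 E_{a,w}(z,g)=C_\infty(a)\,\chi(\det g)|\det g|^{a-w}\\
 \times\sum_{v\in(F^2-0)/F^\times}\N\Bigl(\frac{v(\bar z)^{w-a}}{(\bar z-z)^{w-a}\,v(z)^a}\Bigr)\int_{\A_f^\times}\Phi(tvg)\chi^2(t)|t|^{2a-w}\,d^\times t .
\end{multline*}
This has weight $(w,0)$. The series $E_s=E_{s,0}$ is the Godement series attached to $\chi$, to $\Phi$ and to the Gaussian at infinity. It continues meromorphically in $s$, with no poles outside $\{0,1\}$ \cite[\S19]{Jac}.

If $a<w$, then $E_{a,w}=|\det g|^{a-w}\delta^{w-a}E_{2a-w,2a-w}$ is nearly holomorphic. By Poisson summation its $q$-expansion has no constant term, and for $\xi\gg0$ it is given by
\begin{equation}\label{eq:qexp}
 a_\xi(E_{a,w},g)=\chi(\det g)|\det g|^{a-w}\,\N(\xi)^{a-1}\int_{\A_f^\times}\hat\Phi_g(t,\xi/t)\chi^2(t)|t|^{2a-w-1}\,d^\times t .
\end{equation}
Here $\hat\Phi_g$ is the Fourier transform of $v\mapsto\Phi(vg)$ in the second variable. If $\xi\in\cO_p^\times$, this is a finite sum in which only elements of $\Z_p^\times$ are raised to the powers $a$ and $w$. Keeping only these $\xi$, we obtain a bounded analytic family of $p$-adic modular forms $E^{[p]}_{s,w}$, for $s\in\cW$ and even $w\in\cW$. We write $E_s^{[p]}=E_{s,0}^{[p]}$; it is a function on the ordinary locus. We have
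\begin{equation}\label{eq:EFE}
 E_s(\Phi,\chi)=E_{1-s}(\Phi^\vee,\chi^{-1}),\qquad E^{[p]}_{s,w}(\Phi,\chi)=E^{[p]}_{w+1-s,w}(\Phi^\vee,\chi^{-1}).
\end{equation}
The first identity is in \cite[\S19]{Jac}, and the second is the substitution $t\mapsto\xi/t$ in \eqref{eq:qexp}. Both $E_s$ and $E_s^{[p]}$ have trivial central character, and Hecke eigenvalue $q_v(X_v+X_v^*)$ at a good prime $v$. For $E_s$ this also holds at $v\mid p$.

\subsection{A local computation}

The following lemma supplies the local factors both at $p$ and at an auxiliary prime. We omit the subscript $v$ from $q$, $r$, $X$, $X^*$, and write $\cK(v)$ for the principal congruence subgroup of level $v$.

\begin{lemma}\label{lem:local}
 Let $\Pi_v$ be an unramified component of a cuspidal representation. Let $E\mapsto A(E)\in\operatorname{End}(\Pi_v)$ be a $G(F_v)$-equivariant linear map, defined on a representation with trivial central character. Let $E$ be a spherical vector with Hecke eigenvalue $q(X+X^*)$, and let $a$ be the eigenvalue of $A=A(E)$ on the spherical line.
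 \begin{enumerate}[(i)]
  \item If the characteristic polynomial of $\gamma\in G(\cO_v)$ is irreducible modulo $v$, then
  \[
   \Tr\bigl(\gamma A\mid\Pi_v^{\cK(v)}\bigr)=\frac{q+1}{q}\cdot\frac{(1-X)(1-X^*)}{(1-r/q)(1-r^{-1}/q)}\,a .
  \]
  \item If $r\ne1$, the diagonal entry of $A$ at $\alpha_v$, in the $U_v$-eigenbasis of the Iwahori invariants, is
  \[
   \frac{(1-rX)(1-rX^*)}{(1-r)(1-r/q)}\,a .
  \]
 \end{enumerate}
\end{lemma}

\begin{proof}
 As $\Pi_v$ is generic, $r\ne q^{\pm1}$. Under $G(\cO_v)$, the space $\Pi_v^{\cK(v)}$ is the sum of the trivial and Steinberg representations, on which $A$ acts by scalars $a$ and $a'$. Let $e_0\in\Pi_v$ and $e_0^\vee\in\Pi_v^\vee$ be spherical with $\langle e_0,e_0^\vee\rangle=1$. Let $e_1$, $e_1^\vee$ be their translates by $g=\diag(\varpi_v,1)$, and put
 \[
  t=\langle e_1,e_0^\vee\rangle\langle e_0,e_1^\vee\rangle=\frac{q(1+r)(1+r^{-1})}{(q+1)^2}.
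 \]
 Splitting off the spherical part of $e_1$ gives $\langle Ae_1,e_1^\vee\rangle=ta+(1-t)a'$. By equivariance the same quantity is $\langle A(g^{-1}E)e_0,e_0^\vee\rangle$. Averaging over $G(\cO_v)$ shows that this equals $\frac{q}{q+1}(X+X^*)a$. Since $qXX^*=1$, we obtain
 \[
  (1-t)(a-a')=\tfrac q{q+1}(1-X)(1-X^*)\,a,\qquad\text{where}\quad 1-t=\bigl(\tfrac q{q+1}\bigr)^2(1-r/q)(1-r^{-1}/q).
 \]
 The Steinberg character is $-1$ at $\gamma$, so the trace in (i) is $a-a'$. This proves (i).

 Let $c$ be the diagonal entry at $\alpha_v$ of the projector to the spherical line. The trace of its product with $U_v$ is $c\alpha_v+(1-c)\beta_v=\frac q{q+1}(\alpha_v+\beta_v)$. Hence $1-c=\frac q{q+1}\cdot\frac{1-r^{-1}/q}{1-r^{-1}}$. The entry in (ii) is therefore
 \[
  a-(1-c)(a-a')=a\Bigl(1-\frac{(1-X)(1-X^*)}{(1-r^{-1})(1-r/q)}\Bigr),
 \]
 which simplifies to the stated expression.
\end{proof}

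\section{\texorpdfstring{$p$}{p}-adic \texorpdfstring{$L$}{L}-functions}

This section recalls the Deligne--Ribet $L$-function and constructs $\LRS$.

\subsection{Hecke characters}\label{sec:DR}

By \cite{DR}, there is a meromorphic function $L_p(\chi,\cdot)$ on $\cW_\chi$ such that
\[
 L_p(\chi,s)=\prod_{\pp\mid p}(1-X_\pp)\cdot L(\chi,s)\qquad\text{for integers $s\le0$ in $\cW_\chi$.}
\]
For any prime $v\nmid p$ at which $\chi$ is unramified, $(1-\chi(v)q_v^{1-s})L_p(\chi,s)$ is analytic and bounded by $1$. In particular, the only possible pole is at $s=1$ when $\chi=1$. By Colmez's residue formula \cite{Col}, this pole is present if and only if (Leo) holds.

On the other half of $\cW$ we set $L_p(\chi,s)=L_p(\chi^{-1},1-s)$. For $F=\Q$ this differs from the convention of \cite{Das,AL} by an invertible $\varepsilon$-factor.

For $a\ge2$ with $\chi_\sigma(-1)=(-1)^a$, the complex functional equation reads
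\begin{equation}\label{eq:HeckeFE}
 C_\infty(a)L(\chi,a)=2^{-d}\,\varepsilon_\chi\,N_\chi^{-a}\,L(\chi^{-1},1-a).
\end{equation}
Here $\varepsilon_\chi$ is a $p$-adic unit and $N_\chi$ is an integer prime to $p$, both independent of $a$.

\subsection{Coleman families}\label{sec:families}

Let $U$ be a closed polydisc of small radius $\rho$ around an integral weight, with coordinates $k_\sigma$ and $k-2\nu$. Let $\cX$ be a small affinoid strict neighbourhood of the multiplicative ordinary locus in the minimal compactification of level $\cK^p\Iw$.

By \cite[\S\S3--4]{AIP}, the overconvergent cusp forms on $\cX$ with weight in $U$ form a projective Banach $\cO(U)$-module $S_U$. The Hecke operators act on it, and $U_p$ is compact. Its fibre $S_k^\dagger$ at an integral weight is the space of sections over $\cX$ of the coherent sheaf of cusp forms. For fixed $h$, the forms of $U_p$-slope $\le h$ in $S_k^\dagger$ are classical once $\kmin$ is large \cite{Bij}.

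\begin{definition}\label{def:noble}
 A \emph{refinement} of $\Pi$ is an ordering $(\alpha_\pp,\beta_\pp)$ of the two eigenvalues of each $U_\pp$. Its slope is $h=\sum_\pp v_p(\alpha_\pp)$. It is \emph{noble} if the following conditions hold:
 \begin{itemize}
  \item $\alpha_\pp\ne\beta_\pp$ for all $\pp$, and $h<\kmin-1$;
  \item at every tame level, its generalised eigenspace in $S^\dagger_k$ consists of classical forms.
 \end{itemize}
\end{definition}

For $F=\Q$ the second condition follows from the first, by Coleman's theorem \cite{Cole}.

Fix a noble refinement, and take $U$ centred at its weight. After shrinking $U$, there is a slope $\le h$ decomposition of $S_U$, and the generalised eigenspace lifts to a free summand $M=eS_U^{\le h}$. The idempotent $e$ is a polynomial over $\cO(U)$ in the $U_\pp$ and the Hecke operators at good primes. We also write $e$ for the projection $S_U\to M$, and we call $M$ the \emph{Coleman family}.

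The central fibre of $M$ is a simple module for the tame Hecke algebra. By Burnside's theorem and Nakayama's lemma, after shrinking $U$ again this algebra surjects onto $\operatorname{End}M$. Hence the $U_\pp$ and the Hecke operators at good primes act on $M$ by scalars. Let $\alpha\in\cO(U)$ be the eigenvalue of $U_p$. We may assume that $\alpha$ has constant valuation $h$, and that $k_\sigma-i$ is invertible on $U$ for integers $2\le i\le h+1$.

An integral weight $k\in U$ is \emph{noble} if $M_k$ is the eigenspace of a noble refinement of some $\Pi_k$. This holds whenever $\kmin$ is large. Indeed $M_k$ is then classical and simple, while a Steinberg component at $\pp$, or an equality $\alpha_\pp=\beta_\pp$, would force a large slope.

Fix $\ff\in M$ and $\eta\in M^\vee$. At a noble weight, $p$-stabilisation identifies $M_k$ with the forms in $\Pi_k$ of level $\cK^pG(\cO_p)$. Let $f_k$ and $\eta_k$ correspond to $\ff$ and $\eta$, and extend $\eta_k$ by orthogonal projection. We define
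\[
 \cR_k(s)=\eta_k(f_kE_s).
\]
Unfolding gives \eqref{eq:R}, and at any given $(k,s)$ the test data can be chosen so that $Z_k(s)\ne0$ \cite[\S\S14, 19]{Jac}.

Finally, let $U^\circ\subset U$ be the affinoid on which $|k_\sigma-i|_p\ge\rho$ for all $\sigma$ and all $i\in\Z$. Its reduction is the complement of finitely many hyperplanes, so the restriction $\cO(U)\to\cO(U^\circ)$ is an isometry.

\subsection{Continuation from the integers}

The next lemma passes from integers $s$ to all of $\cW$. It is close in spirit to the interpolation of norms in \cite{GPR}. For $1/p\le\varrho<1$ in $p^\Q$, let $\cW(\varrho)$ be the affinoid $|s(1+p)-1|_p\le\varrho$.

\begin{lemma}\label{lem:cont}
 Let $\mathcal A$ be a reduced affinoid algebra, and $u$ a compact operator on a projective Banach $\mathcal A$-module having a slope $\le h$ decomposition. Let $T$ be a bounded operator commuting with $u$. Suppose that $uT=\alpha T$ on the slope $\le h$ part, where $\alpha\in\mathcal A$ has constant valuation $h$. For $j\ge0$, let $\Lambda_j$ be an $\mathcal A$-linear form of norm $\le C^{j+1}$ on the compact operators.

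 Let $(a_n)_{n\ge n_0}$ be a bounded sequence in $\mathcal A\mathbin{\hat\otimes}\cO(\cW(\varrho'))$ with $a_n(j+1)=\Lambda_j(Tu^n)$ for all $j$. Then $\alpha^{-n}a_n$ converges in $\mathcal A\mathbin{\hat\otimes}\cO(\cW(\varrho))$ for every $\varrho<\varrho'$.
\end{lemma}

\begin{proof}
 Let $Q(Y)=\det(1-Yu)$ and $a(Y)=\sum a_nY^n$, and write $Qa=\sum b_nY^n$. The $b_n$ are bounded. The Fredholm resolvent $Q(Y)(1-Yu)^{-1}$ is entire \cite[\S3]{Buz}, so $|b_n(j+1)|\le C^{j+1}\epsilon_n$ with $\epsilon_n^{1/n}\to0$.

 On each component of $\cW(\varrho')$, divide $b_n$ by the monic polynomial in $s(1+p)-1$ vanishing at the first $J$ positive integers of that component. On $\cW(\varrho)$ the divisible part has norm $O((\varrho/\varrho')^J)$. The remainder is a Lagrange polynomial whose denominators have absolute value at least $p^{-2J}$, so its norm is at most $C_1^J\epsilon_n$. Taking $J$ to be any fixed multiple of $n$ shows that $\|b_n\|^{1/n}\to0$ on $\cW(\varrho)$. Thus $Qa$ is entire there.

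 Write $Q=Q_1Q_2$, where $Q_1$ is the polynomial factor of slope $\le h$ and $Q_2$ is invertible on the disc $|Y|\le p^h$. Then $(1-\alpha Y)Q_1a$ converges on this disc. Its remainder on division by $Q_1$ vanishes at every $s=j+1$, by the hypothesis on $T$, and so is zero. Hence $(1-\alpha Y)a$ converges on the disc. Its partial sums at $Y=\alpha^{-1}$ are the $\alpha^{-n}a_n$.
\end{proof}

\subsection{The Rankin--Selberg \texorpdfstring{$L$}{L}-function}

Let $B$ be the disc of parallel weights $|w|_p\le\rho$, and write $(x)_i=x(x+1)\cdots(x+i-1)$. Inside these symbols, $s\in\cW$ stands for its derivative at $1$. For $f$ of weight $k-w$, put formally
\begin{equation}\label{eq:D}
 D_sf=\sum_{m\in\Z_{\ge0}^I}c_m\,\theta^m\bigl(f\cdot\theta^{-m}E^{[p]}_{s,w}\bigr),\qquad
 c_m=\prod_\sigma\frac{(1-s)_{m_\sigma}(s-w)_{m_\sigma}}{m_\sigma!\,(2-k_\sigma)_{m_\sigma}}.
\end{equation}
Let $D_s^{\le h}$ be the part with $|m|\le h$. Its coefficients are analytic on $U\times B\times\cW$.

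Suppose that $s=j+1$ with $j\ge0$ an integer. Then $E^{[p]}_{s,w}=\theta^j\mathcal E_j$, where $\mathcal E_j=|\det g|^{-j}E^{[p]}_{1,w-2j}$ has weight $(w-2j,-j)$, and only the terms with all $m_\sigma\le j$ survive. In this case \eqref{eq:D} is the usual formula for the holomorphic projection $\pr(f\cdot\delta^j\mathcal E_j)$. It is a multiple of the $j$-th Rankin--Cohen bracket of $f$ and $\mathcal E_j$. In particular it is given by an algebraic bi-differential operator, equivariant for $G(\A_f^p)$.

\begin{lemma}\label{lem:bound}
 If $\cX$ is small enough, then for all $j\ge0$ the operator $\prod_\sigma(2-k_\sigma)_j\cdot D_{j+1}$ preserves overconvergent cusp forms on $\cX$, analytically over $U\times B$. Over $U^\circ\times B$, the norm of $D_{j+1}$ is at most $C^{j+1}$, with $C$ independent of $j$.
\end{lemma}

\begin{proof}
 The weights $w'=w-2j$ lie in a fixed affinoid. Over it, $E^{[p]}_{1,w'}$ is the $p$-depletion of an ordinary Eisenstein family, once a possible pole of the constant term has been cleared. That family overconverges with a uniform radius, because the slope $0$ part of the module of overconvergent forms of parallel weight \cite{KL} is finite and contains its classical members. Depletion shrinks the radius by a fixed factor. So the $\mathcal E_j$ converge on a fixed $\cX$, with bounded norm.

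 In \cite{AIP}, forms with weights in a fixed affinoid are functions on a fixed quasi-compact open subset of the bundle of frames of the Hodge bundle. Pull them back to a quasi-compact open subset, surjecting onto it, of the bundle of frames of $H^1_{\mathrm{dR}}$ adapted to the Hodge filtration. There the $\delta_\sigma$ are algebraic vector fields, given by the Gauss--Manin connection \cite{Kat}, and so they are bounded operators. The lemma follows, since $D_{j+1}f=\sum c_m\delta^m(f\,\delta^{j-m}\mathcal E_j)$ and $|c_m|_p\le\rho^{-|m|}$ on $U^\circ\times B$.
\end{proof}

\begin{proposition}\label{prop:RS}
 There is a unique analytic function $\LRS$ on $U\times B\times\cW$ such that
 \begin{equation}\label{eq:RSinterp}
  \LRS(k,w,j+1)=\eta\bigl(e\,\pr(\ff_{k-w}\cdot E^{[p]}_{j+1,w})\bigr)
 \end{equation}
 for all integral weights $k$, $w$ and all integers $0\le j<\kmin-1$.
\end{proposition}

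\begin{proof}
 After shrinking $U$, the $q$-expansion principle lets us write $\eta$ as an $\cO(U)$-linear combination of Fourier coefficients. Let $T$ be a polynomial in the Hecke operators acting as $e$ on $S_U^{\le h}$. Put $a_n=\eta(TU_p^nD_s\ff_{k-w})$, and define $a_n^{\le h}$ in the same way using $D_s^{\le h}$.

 On $U^\circ\times B\times\cW(\varrho')$ we have $|c_m|_p\le C_2^{|m|}$. By \eqref{eq:Utheta}, for large $n$ the series defining $a_n$ converges there, the $a_n$ are bounded, and $\alpha^{-n}(a_n-a_n^{\le h})\to0$. By Lemmas~\ref{lem:cont} and~\ref{lem:bound}, $\alpha^{-n}a_n$ converges on $U^\circ\times B\times\cW(\varrho)$. Hence so does $\alpha^{-n}a_n^{\le h}$.

 The functions $a_n^{\le h}$ are analytic over $U$, so by the isometry the convergence holds over $U$ as well. Let $\LRS$ be the limit. At a point as in \eqref{eq:RSinterp}, the sum \eqref{eq:D} is finite and has no poles, and \eqref{eq:Utheta} gives the stated value. These points are Zariski-dense, which gives uniqueness.
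\end{proof}

For $0\le j<w$ the series $E^{[p]}_{j+1,w}$ is a classical nearly holomorphic form. When $k$ and $k-w$ are noble, \eqref{eq:RSinterp} is then the period which represents a critical value of $\Pi_{k-w}\times\Pi_k^\vee\otimes\chi$, with the usual modified Euler factor at $p$ \cite{Hid}, \cite[\S2.2]{Loe}. These points are already Zariski-dense, so $\LRS$ is the $p$-adic Rankin--Selberg $L$-function in the usual sense. See \cite{Kaz} for a related construction by $p$-adic iteration of the Gauss--Manin connection.

\section{Eisenstein series at CM points}\label{sec:CM}

In this section we compare the sums of $E_s$ and $E_s^{[p]}$ over an orbit of CM points.

\subsection{Sums over CM orbits}

Let $K/F$ be a CM extension in which all $\pp\mid p$ split. Let $\epsilon$ be its quadratic character, and $\chi_K=\chi\circ N_{K/F}$. Embed $K$ in $\C^I$ by a CM type. Let $x\in K\cap\HH$ satisfy $\cO_px+\cO_p=\cO_{K,p}$, so that $x-\bar x$ is a unit at $p$. The isomorphism $F^2\cong K$ given by $v\mapsto v(x)$ identifies $K^\times$ with the stabiliser of $x$ in $G(F)^+$.

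Let $g\in G(\A_f^p)$. Let $V$ be an open subgroup of $\A_{K,f}^\times\cap g\cK^pG(\cO_p)g^{-1}$ containing the scalars in that group. We call the finite family
\[
 O=\bigl((x,tg)\bigr)_{t\in K^\times\backslash\A_{K,f}^\times/V}
\]
a \emph{CM orbit}, and we choose representatives with $t_p=1$. The orbit is \emph{ordinary} if $x$ has ordinary reduction. This means that the CM type consists of the embeddings inducing one chosen prime above each $\pp$.

\begin{theorem}\label{thm:CM}
 For each CM orbit there is a finite sum $P_O(s)=\sum_i\lambda_i\mu_i^s$, where the $\mu_i$ are $p$-adic units and the $\lambda_i$ are bounded in terms of $\cK^p$ and $\Phi$ only, with the following properties.
 \begin{enumerate}[(i)]
  \item For integers $s\ge2$ in $\cW_\chi$, we have $\sum_{y\in O}E_s(y)=2^dP_O(s)\,L(\chi,s)\,L(\chi^{-1}\epsilon,1-s)$.
  \item If $O$ is ordinary and \textup{(Leo)} holds, then $\mu_i\in\Z_p^\times$, and on $\cW_\chi$ we have
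  \[
   \sum_{y\in O}E_s^{[p]}(y)=P_O(s)\,L_p(\chi,s)\,L_p(\chi^{-1}\epsilon,1-s).
  \]
 \end{enumerate}
\end{theorem}

Fix an integer $s\ge2$ in $\cW_\chi$. In the rest of this section, limits are taken as $n\to\infty$, with
\[
 w=3\cdot n!,\qquad a=2\cdot n!+s,\qquad b=n!+1-s .
\]
Thus $a+b=w+1$, and $\mu^w\to1$ for every $p$-adic unit $\mu$. Choose an unramified Hecke character $\psi_{w_1}$ of $K$, for some $w_1>0$, with
\[
 \psi_{w_1}((\beta))=\N(\beta)^{-w_1}\quad(\beta\in K^\times),\qquad\psi_{w_1}(\mathfrak n\cO_K)=\Nm(\mathfrak n)^{-w_1}\quad(\mathfrak n\subset\cO).
\]
This exists when $w_1$ is sufficiently divisible. Put $\psi_w=\psi_{w_1}^{w/w_1}$. If $x$ is ordinary, put $\Omega^w=H(x,1)^{w/w_0}$. The theorem rests on the following analogue of Gross's formula.

\begin{proposition}\label{prop:Gross}
 If $x$ is ordinary and \textup{(Leo)} holds, then
 \[
  \frac{L(\psi_w\chi_K,a-w)}{\Omega^w\,L(\chi\epsilon,a)}\longrightarrow2^{-d}L_p(\chi,s).
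 \]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:CM}, given Proposition~\ref{prop:Gross}]
 Since $K^\times$ acts simply transitively on $F^2-0$, the sum $\sum_t\psi_w(t)E_{a,w}(x,tg)$ over $O$ unfolds to
 \[
  c\,C_\infty(a)\,\N(\bar x-x)^{a-w}\chi(\det g)|\det g|^{a-w}\sum_{t\in\A_{K,f}^\times/V}\Phi(tg)\,\psi_w\chi_K(t)\,|t|^{a-w}.
 \]
 Neatness gives $K^\times\cap V\subset F^\times$, so the constant $c$ depends only on the scalars in $\cK^p$. The last sum is a Tate integral for the counting measure. It equals $L(\psi_w\chi_K,a-w)$ times a finite sum of terms $\psi_w(\fb)\Nm(\fb)^{w-a}$, with $\fb$ prime to $p$. The coefficients are integral combinations of values of $\Phi$ multiplied by roots of unity. We may therefore write
 \begin{equation}\label{eq:toric}
  \sum_t\psi_w(t)E_{a,w}(x,tg)=Q(\psi_w,a-w)\,C_\infty(a)\,L(\psi_w\chi_K,a-w).
 \end{equation}
 Put $P_O(s)=4^{-d}\varepsilon_{\chi\epsilon}N_{\chi\epsilon}^{-s}\,Q(1,s)$. The same calculation applies with $(s,0)$ in place of $(a,w)$. Together with \eqref{eq:HeckeFE}, this gives (i).

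 Suppose that $O$ is ordinary. Then $\N(\bar x-x)$ is a norm from $\cO_p^\times$, so the $\mu_i$ lie in $\Z_p^\times$. As $a$ and $w-a$ both tend to infinity, \eqref{eq:qexp} shows that $\|E_{a,w}-E_s^{[p]}\|\to0$. The numbers $\psi_{w_1}(t)$ and $H(x,tg)/H(x,1)$ are $p$-adic units. By (Q2), the left side of \eqref{eq:toric} divided by $\Omega^w$ tends to $\sum_OE_s^{[p]}$.

 By Proposition~\ref{prop:Gross} and \eqref{eq:HeckeFE}, the right side divided by $\Omega^w$ tends to the right side of (ii). So (ii) holds at the integers $s\ge2$ in $\cW_\chi$, and these are Zariski-dense.
\end{proof}

\subsection{A theta lift}

For $v,u\in F^2$ put $[v,u]=v_1u_2-v_2u_1$. For $z_1,z_2\in\HH$ with imaginary parts $y_1,y_2$, put
\[
 P=z_1v(z_2)+u(z_2),\qquad P'=\bar z_1v(z_2)+u(z_2).
\]
Then $|P'|^2-|P|^2=4y_1y_2[v,u]$ in each coordinate. For a Schwartz function $\varphi$ on $\A_f^2\times\A_f^2$, and $\tau\in\HH$ with imaginary part $y$, define
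\begin{equation}\label{eq:Theta}
 \Theta=\sum_{v,u}\varphi(v,u)\,\N\Bigl(y\Bigl(\frac{\bar P}{y_1y_2}\Bigr)^{w}\exp\Bigl(-\frac{\pi y|P|^2}{y_1y_2}\Bigr)\Bigr)\ee([v,u]\tau).
\end{equation}
Let $\Gamma\subset\SL_2(\cO)$ be a small principal congruence subgroup, of level prime to $p$, which fixes $\varphi$ in the Weil representation. Write $\Gamma_\infty=\Delta\ltimes\Lambda$, with $\Delta$ a group of totally positive units and $\Lambda$ a lattice. For a holomorphic form $f$ of weight $w$ on $\Gamma$, not necessarily cuspidal, put
\[
 \Psi(f,\varphi)(z_1,z_2)=\int_{\Gamma\backslash\HH}f\,\Theta\,\N(y)^w\,d\mu(\tau),
\]
where $d\mu$ is the hyperbolic measure. The next lemma follows the standard unfolding of such lifts; compare \cite[\S14]{Bor}.

\begin{lemma}\label{lem:theta}
 The function $\Psi(f,\varphi)$ is a holomorphic modular form of weight $w$ in each variable, of a level prime to $p$ which depends only on $\varphi$. It has an expansion
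 \[
  \Psi(f,\varphi)=\sum_{c}\Psi_c(z_2)+(-2i)^{dw}\sum_{\xi\gg0}(T_\xi f)(z_2)\,\ee(\xi z_1),
 \]
 where $\|T_\xi f\|\le C\|f\|$ with $C$ independent of $\xi$ and $w$, and $c$ runs over the cusps of $\Gamma$. We have
 \[
  \Psi_\infty(z)=\vol(\R^I/\Lambda)\,a_0(f)\,\frac{(w-1)!^d}{\pi^{dw}}\sum_{u\in(F^2-0)/\Delta}\varphi(0,u)\,\N(u(z))^{-w}.
 \]
 The other $\Psi_c$ are given by the same formula after moving $c$ to $\infty$ by an element of $\SL_2(\cO_{(p)})$.
\end{lemma}

\begin{proof}
 The term $v=u=0$ vanishes, so $\Theta$ decays rapidly at the cusps and the integral converges. The transformation law in $z_1$ and $z_2$ is visible in \eqref{eq:Theta}. Apply Poisson summation in $u$, using
 \[
  \int_\C\bar P^we^{-c|P|^2+\lambda\bar P+\mu P}\,d^2P=\frac\pi c\Bigl(\frac\mu c\Bigr)^we^{\lambda\mu/c}.
 \]
 With $J=\tau v(\bar z_2)+v'(\bar z_2)$, this gives
 \[
  \Theta=\sum_{v,v'}\hat\varphi(v,v')\,\N\Bigl(y_1\Bigl(\frac{-J}{yy_2}\Bigr)^{w}\exp\Bigl(-\frac{\pi y_1|J|^2}{yy_2}\Bigr)\Bigr)\ee([v,v']\bar z_1).
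 \]
 The group $\Gamma$ now acts linearly on the pairs $(v,v')$, and we unfold along its orbits.

 If $\xi=[v,v']\ne0$, the stabiliser is trivial, and the Gaussian makes the unfolding absolutely convergent. Work one coordinate at a time, and put $\tau_0=-v'(z_2)/v(z_2)$. The Gaussian is radial about $\tau_0$ if $\xi_\sigma>0$, and about $\bar\tau_0$ if $\xi_\sigma<0$. Since $fJ^w$ is holomorphic, its integral is its value at the centre times the mass of the Gaussian. In the second case $J$ vanishes at the centre. In the first, $J(\tau_0)=2iy_2\xi/v(z_2)$ and the mass is $e^{-4\pi\xi y_1}/(\xi y_1)$. We obtain the stated terms, with
 \[
  (T_\xi f)(z)=\N(\xi)^{w-1}\sum_{(v,v')\bmod\Gamma,\ [v,v']=\xi}\hat\varphi(v,v')\,\N(v(z))^{-w}f\bigl(-v'(z)/v(z)\bigr).
 \]
 This is a combination of Hecke operators whose coefficients are values of $\hat\varphi$. At $p$ each of them is the standard operator $T(\xi\cO_p)$, which preserves integral $q$-expansions. This gives the bound.

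 The pair $(0,0)$ contributes nothing. The other pairs with $\xi=0$ fall into classes indexed by $\mathbb P^1(F)$, and those with $v=0$ belong to $\infty$. Reversing the Poisson summation shows that their sum is the part $v=0$ of \eqref{eq:Theta}. It decays rapidly as $\N(y)$ tends to $0$ or to $\infty$. Integrating it against $f\,\N(y)^w$ over $\Gamma_\infty\backslash\HH$ gives $\Psi_\infty$, by Euler's integral. The other cusps are treated in the same way. Holomorphy follows from the expansion, applied to $\varphi$ and its translates.
\end{proof}

\subsection{Passage to the limit}

Put $Z_w=(w-1)!^d\pi^{-dw}\zeta_F(w)$. By \eqref{eq:HeckeFE} and (Leo),
\begin{equation}\label{eq:pole}
 |Z_w|_p\longrightarrow\infty .
\end{equation}

\begin{lemma}\label{lem:Elimit}
 Let $\phi$ be a Schwartz function on $\A_f^2$ invariant under $\Delta$, and put $\kappa=[\cO^\times:\Delta]/h_F$. Then, in the norm on $q$-expansions,
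 \[
  \zeta_F(w)^{-1}\sum_{u\in(F^2-0)/\Delta}\phi(u)\,\N(u(z))^{-w}\longrightarrow\kappa\,\phi(0).
 \]
\end{lemma}

\begin{proof}
 As in \eqref{eq:qexp}, the non-constant coefficients are $O(Z_w^{-1})$. By Fourier inversion on $\A_f^\times/F^\times$, the constant term is
 \[
  \frac{\kappa}{\zeta_F(w)}\sum_{\chi'}\int_{\A_f^\times}\phi(0,t)\chi'(t)|t|^w\,d^\times t,
 \]
 where $\chi'$ runs over finitely many totally even characters unramified at $p$. Each integral is $L(\chi',w)$ times a Laurent polynomial in the numbers $q_v^{-w}$ with $v\nmid p$, and these numbers tend to $1$. For $\chi'\ne1$ we have $L(\chi',w)/\zeta_F(w)=O(Z_w^{-1})$, by \S\ref{sec:DR}. For $\chi'=1$ the polynomial tends to $\phi(0)$.
\end{proof}

\begin{lemma}\label{lem:divide}
 There are finitely many weight one theta series $\vartheta_i=\sum_{\lambda\in K}\phi_i(\lambda)\ee(\lambda\bar\lambda\tau)$ with the following property. Let $\Gamma$ fix them all. Then every form $f$ on $\Gamma$ of sufficiently large parallel weight can be written as $\sum\vartheta_if_i$, with $\|f_i\|\le C\|f\|$ and $C$ independent of the weight.
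\end{lemma}

\begin{proof}
 The span of all such theta series is stable under $\SL_2(\cO_{(p)})$. This group has dense orbits on $\HH$ and is transitive on the cusps. Since some constant term is non-zero, the series have no common zero on the minimal compactification, and finitely many of them already have none.

 Take a finite set of generators of the algebra of integral forms, using (Q1). By the Nullstellensatz, a power of each generator, multiplied by a power of $p$, lies in the integral ideal generated by the $\vartheta_i$. Every monomial of large weight is divisible by one of these powers. So a fixed power of $p$ multiplies all integral forms of large weight into the ideal.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Gross}]
 Let $\fa$ be a fractional ideal of $K$ prime to $p$, and put $\varsigma(\mathfrak n)=\sum_{\mathfrak e\mid\mathfrak n}\chi(\mathfrak e)\Nm(\mathfrak e)^{b-1}$. For a small $\Gamma$ independent of $n$, consider the forms
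 \begin{gather*}
  G_a=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\N(j(\gamma,\tau))^{-a},\qquad
  \vartheta=\sum_{\beta\in\fa}\N(\beta)^w\,\ee(\beta\bar\beta\tau),\\
  G_b=2^{-d}L(\chi,1-b)+\sum_{0\ll\xi\in N_{K/F}\fa}\varsigma(\xi N_{K/F}\fa^{-1})\,\ee(\xi\tau).
 \end{gather*}
 They have weights $a$, $w+1$ and $b$ respectively; for the last, see \cite[\S6]{DR}.

 The sequence $\|G_b\|$ is bounded, since its constant term tends to $2^{-d}L_p(\chi,s)$. The sequence $\|G_a\|$ is also bounded. Indeed, by M\"obius inversion, the non-constant coefficients of $G_a$ are bounded combinations of the numbers $(C_\infty(a)L(\chi',a))^{-1}$, for finitely many characters $\chi'$ of parity $(-1)^a$ and conductor prime to $p$. By \eqref{eq:HeckeFE}, $C_\infty(a)L(\chi',a)$ tends to a unit times $L(\chi'^{-1},1-s)$, which is non-zero as $s\ge2$.

 By Lemma~\ref{lem:divide}, write $G_aG_b=\sum\vartheta_if_i$ with $\|f_i\|$ bounded. At $z_1=z_2=x$, the map
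 \[
  (v,u)\longmapsto(\lambda,\beta)=(P',P)/(x-\bar x)
 \]
 identifies $F^2\times F^2$ with $K\times K$. It preserves the standard lattices at $p$, and takes $[v,u]$ to $\lambda\bar\lambda-\beta\bar\beta$. Let $\varphi_i$ correspond to $\phi_i\otimes1_\fa$. The kernel for $\varphi_i$ at $(x,x)$ is then $\N(-2i/\im x)^w\,\N(y)\,\vartheta_i\bar\vartheta$. We evaluate $\Psi=\sum_i\Psi(f_i,\varphi_i)$ at $(x,x)$ in two ways.

 First, it is a multiple of the Petersson product of $G_aG_b$ with $\vartheta$. Unfolding $G_a$, which is allowed as $2a-w>2$, gives
 \[
  \Psi(x,x)=\vol(\R^I/\Lambda)\,\N\Bigl(\frac{-i}{2\im x}\Bigr)^{w}\frac{(w-1)!^d}{\pi^{dw}}\sum_{\beta\in(\fa-0)/\Delta}\varsigma\bigl(N_{K/F}(\beta\fa^{-1})\bigr)\,\N(\beta)^{-w}.
 \]
 The $w$-th power in front tends to $1$.

 Second, apply Lemmas~\ref{lem:theta} and~\ref{lem:Elimit} to $Z_w^{-1}\Psi$. The terms $T_\xi f_i$ contribute $o(1)$, by \eqref{eq:pole}. The Weil representation of $K\times K$ is the tensor product of those of the two factors. Hence, up to $o(1)$, a cusp contributes a fixed multiple of the constant term there of $\sum\vartheta_if_i=G_aG_b$. This constant term vanishes except at $\infty$. So the $q$-expansion of $Z_w^{-1}\Psi$ tends to the constant
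 \[
  \vol(\R^I/\Lambda)\,\kappa\,2^{-d}L_p(\chi,s).
 \]
 By (Q2) in each variable, $Z_w^{-1}\Omega^{-2w}\Psi(x,x)$ has the same limit. Comparing the two evaluations, we find
 \begin{align*}
  \sum_{\beta\in(\fa-0)/\Delta}\varsigma\bigl(N_{K/F}(\beta\fa^{-1})\bigr)\,\N(\beta)^{-w}&=\zeta_F(w)\,\Omega^{2w}\bigl(\kappa\,2^{-d}L_p(\chi,s)+o(1)\bigr).
 \intertext{Evaluating Lemma~\ref{lem:Elimit} at $x$ gives also}
  \sum_{\beta\in(\fa-0)/\Delta}\N(\beta)^{-w}&=\zeta_F(w)\,\Omega^{w}\bigl(\kappa+o(1)\bigr).
 \end{align*}
 Multiply both equations by $\psi_w(\fa)^{-1}=1+o(1)$. Sum over representatives $\fa$ of the class group, using the same $\Gamma$ for all of them, and divide. The result is
 \[
  \frac{\sum_\fb\psi_w(\fb)\,\varsigma(N_{K/F}\fb)}{\Omega^w\sum_\fb\psi_w(\fb)}\longrightarrow2^{-d}L_p(\chi,s),
 \]
 where $\fb$ runs over the integral ideals of $K$.

 By Rankin's Euler product identity, the quotient of the two sums is $L(\psi_w\chi_K,a-w)/L(\chi\epsilon,a)$ with the factors at the conductor of $\chi$ removed. At each removed prime, the quotient of Euler factors tends to the Euler factor of $L(\chi,s)$, which is $1$.
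\end{proof}

\section{Trace formulae}

We now compute the two traces. The results of this section do not use (Leo).

\subsection{Fixed points}\label{sec:fixed}

Let $\ell$ be a good prime, and let $\cK$ be obtained from $\cK^p\Iw$ by replacing $G(\cO_\ell)$ with $\cK(\ell)$. Fix $\gamma_\ell\in G(\cO_\ell)$ whose characteristic polynomial is irreducible modulo $\ell$. Let $\cT$ be a double coset operator of level $\cK$ with the following components:
\begin{itemize}
 \item $\gamma_\ell$ at $\ell$;
 \item $U_\pp^{n_\pp}$ at each $\pp\mid p$, where $n_\pp\ge n\ge1$;
 \item any double coset at the other primes.
\end{itemize}
Then $\cT=p_{1*}p_2^*$ for a correspondence which is finite \'etale away from the cusps. We include the map of automorphic sheaves, and the normalising factor, in $p_2^*$.

A fixed point $y$ of the correspondence is given by a point $(x,g)$ and an element $\gamma\in G(F)^+$, such that $\gamma x=x$ and $g^{-1}\gamma g$ lies in the double coset. Put $u=j(\gamma,x)\in\C^I$, so that $\det\gamma=u\bar u$. Near $x$, use the coordinates $t_\sigma=(z_\sigma-x_\sigma)/(z_\sigma-\bar x_\sigma)$ and the trivialisation $(z-\bar x)^{-k}$. The branch of $\cT$ through $y$ then acts on monomials by
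\begin{equation}\label{eq:branch}
 t^i\longmapsto\omega_y\,\zeta^i\,t^i,\qquad\zeta=u/\bar u,\qquad\omega_y=u^k(u\bar u)^{-\nu}\prod_\pp\prod_{\sigma\mid\pp}p^{n_\pp(\nu_\sigma-1)} .
\end{equation}
With $c_m$ as in \eqref{eq:D} for $w=0$, define the local term
\[
 \tau_y=\omega_y\sum_mc_m\prod_\sigma(1-\zeta_\sigma)^{-1-m_\sigma}.
\]
Let $\tau_y^{\le h}$ be the part with $|m|\le h$. When $s$ is a positive integer, we have an equality of rational functions of $\zeta$,
\begin{equation}\label{eq:formal}
 \tau_y=\omega_y\sum_{i}\lambda_i\,\zeta^i,\qquad\text{where}\quad\lambda_i=\sum_mc_m\prod_\sigma\binom{i_\sigma+m_\sigma}{m_\sigma}.
\end{equation}

\begin{lemma}\label{lem:fixed}\leavevmode
 \begin{enumerate}[(i)]
  \item No cusp is fixed. The fixed points are transversal and form finitely many CM orbits, on each of which $u$ is constant. The prime $\ell$ is inert in their CM fields.
  \item A fixed point lies over $\cX$ if and only if all $u_\sigma$ are $p$-adic units. In this case it is ordinary, $\omega_y$ is analytic in the weight, and $|\omega_y\prod_\sigma(1-\zeta_\sigma)^{-1-m_\sigma}|_p\le p^{-n|m|}$.
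  \item For the other fixed points $|\tau_y|_p\le Cp^{-n(\kmin-1)}$, if $1\le s<\kmin$ is an integer. Here $C$ depends only on $k$ and $s$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 The condition at $\ell$ makes $K=F[\gamma]$ a field in which $\ell$ is inert. So $\gamma$ fixes no cusp, and $\zeta_\sigma\ne1$ for all $\sigma$. The fixed points are therefore isolated and transversal, and so finite in number.

 At $\pp$ the trace of $\gamma$ is a unit and its determinant has valuation $n_\pp$. Hence $\pp$ splits in $K$, we have $\cO_p[\gamma]=\cO_{K,p}$, and $\{v_p(u_\sigma),v_p(\bar u_\sigma)\}=\{0,n_\pp\}$ for $\sigma\mid\pp$. Replacing $g$ by $tg$, for $t\in\A_{K,f}^\times$, gives another fixed point with the same $\gamma$. This proves (i).

 In terms of moduli, $\gamma$ is an endomorphism of the abelian variety which acts by $u$ on the Lie algebra, and whose kernel at $p$ is complementary to the level subgroup. So the level subgroup is multiplicative if and only if $u$ is a unit. On $\cX$ the correspondence divides the Hodge height by at least $p$, so its fixed points there are ordinary. In that case $u$ and $u\bar u/(p^{n_\pp})_\pp$ lie in $\cO_p^\times$, which gives the analyticity. The estimates in (ii) and (iii) follow from \eqref{eq:branch} and the valuations of $u_\sigma$ and $\bar u_\sigma$.
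\end{proof}

\subsection{The archimedean formula}

\begin{proposition}\label{prop:arch}
 Let $s\in\cW_\chi$ be an integer with $2\le s\le\kmin-2$. On classical cusp forms of weight $k$ and level $\cK$, the trace of $f\mapsto\cT\pr(fE_s)$ is $\sum_y\tau_yE_s(y)$, summed over all fixed points.
\end{proposition}

\begin{proof}
 The trace is the integral of $E_s$ against the kernel of $\cT$ restricted to the diagonal. On $G(\A_F)$ this kernel is $\sum_\gamma\varphi(g^{-1}\gamma g)$, summed over $G(F)$ modulo the central units in $\cK$. The finite part of $\varphi$ is supported on the double coset. The factor $\varphi_\sigma$ is the Bergman kernel: it is supported on $\GL_2^+(\R)$, where up to a constant and a power of the determinant it is $(g_{11}+g_{22}+i(g_{12}-g_{21}))^{-k_\sigma}$.

 \emph{Convergence.} Near a cusp, moved to $\infty$, we may take the $\gamma$ in a lattice and with finitely many determinants. All of them have $\gamma_{21}\ne0$, by the condition at $\ell$. At $z=x+iy$, the term of $\gamma$ is bounded by a constant times
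 \[
  \prod_\sigma\bigl(1+|\gamma_{21}|y+|\gamma_{11}-\gamma_{21}x|+|\gamma_{22}+\gamma_{21}x|\bigr)_\sigma^{-k_\sigma}.
 \]
 Summing over $\gamma_{11}$ and $\gamma_{22}$ gives $O(\prod_\sigma(1+|\gamma_{21}|y)_\sigma^{2-k_\sigma})$. As $\kmin\ge4$, summing over $\gamma_{21}$ then gives $O(\N(y)^{2-\kmin+\varepsilon})$. We have $E_s=O(\N(y)^s)$, and the measure is $d\N(y)/\N(y)^2$. Since $s<\kmin-1$, the sum and integral converge absolutely, and we may treat each conjugacy class separately.

 \emph{Classes split at a real place $\sigma$.} Integrate first over the centraliser of $\gamma$. This unfolds $E_s$ to a Tate integral over the field $F[\gamma]$, so the contribution of the class is a product of local integrals. At $\sigma$ take $\gamma=\diag(\lambda,\mu)$, with $\lambda\mu>0$ and $\lambda\ne\mu$. Modulo the torus and $\mathrm{SO}_2$, take $g=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. As $\chi_\sigma=\operatorname{sgn}^{s-1}$, the Tate integral at $\sigma$ is
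 \[
  \int_{\R^2}(t_1t_2)^{s-1}e^{-\pi(t_1^2+(t_1x+t_2)^2)}\,dt_1\,dt_2,
 \]
 which is a polynomial in $x$ of degree $s-1$. It is integrated over $x\in\R$ against $(\lambda+\mu+i(\lambda-\mu)x)^{-k_\sigma}$. Moving the contour away from the single pole shows that the result is $0$.

 \emph{Totally elliptic classes.} These give one integral over $\HH$ for each fixed point $y$. The monomials $t^i$ are an orthogonal basis of the Bergman space. By Abel summation, the integral is
 \[
  \omega_y\sum_i\zeta^i\,\frac{\langle E_st^i,t^i\rangle}{\langle t^i,t^i\rangle}.
 \]
 Here $E_s$ may be replaced by its average over the rotations about $x$. Since $E_s$ is an eigenfunction of each Laplacian, this average is
 \[
  E_s(y)\prod_\sigma{}_2F_1\Bigl(1-s,s;1;\frac{-|t_\sigma|^2}{1-|t_\sigma|^2}\Bigr).
 \]
 In one variable, the beta integral shows that the mean of $(-|t|^2/(1-|t|^2))^m$ against $|t|^{2i}(1-|t|^2)^{k-2}$ is $(i+1)_m/(2-k)_m$. So the $i$-th quotient above is $\lambda_iE_s(y)$, and \eqref{eq:formal} completes the proof.
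\end{proof}

\subsection{The non-archimedean formula}

\begin{proposition}\label{prop:padic}
 Let $k$ be an integral weight, and $s=j+1$ with $0\le j<\kmin-1$. Then
 \[
  \Tr(\cT D_s\mid S_k^\dagger)=\sum_{y\text{ over }\cX}\tau_y\,E_s^{[p]}(y).
 \]
 The same formula holds over $\cO(U^\circ)$ for every $j\ge0$.
\end{proposition}

\begin{proof}
 Let $\mathcal C=p_1^{-1}(\cX)$, an affinoid which $p_2$ maps to a relatively compact part of $\cX$. For $b\in\cO(\mathcal C)$ and a differential operator $D$ on the sheaf of cusp forms over $\cX$, the operator $p_{1*}\,b\,p_2^*D$ is compact. Denote its trace by $\tau(b,D)$.

 \emph{Localisation.} For $f\in\cO(\cX)$, cyclicity of the trace gives
 \[
  \tau\bigl((p_1^*f-p_2^*f)b,D\bigr)=\tau\bigl(b,[D,f]\bigr).
 \]
 The functions $p_1^*f-p_2^*f$ generate the ideal $\mathcal J$ of the fixed locus, which is finite and reduced. By induction on $r$, we have $\tau(\mathcal J^{r+1},D)=0$ whenever $D$ has order $\le r$. So $\tau$ is a sum of functionals $\operatorname{tr}_y$, one for each fixed point, each depending only on a finite jet at $y$. We regard $\operatorname{tr}_y$ as a linear form on differential operators in the formal coordinates $t_\sigma$.

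 \emph{Order zero.} We claim that $\operatorname{tr}_y(1)=\omega_y/\prod_\sigma(1-\zeta_\sigma)$. Choose $f_1,\dots,f_d\in\cO(\cX)$ which are local parameters at $p_1(y)$, and whose common zero set $Z$ is finite and contains no cusp. Choose $b$ with $b(y)=1$, vanishing at the other fixed points and to high order at the other points of $p_1^{-1}(Z)$. Then $b\,p_2^*f_i=\sum_{i'}a_{ii'}\,p_1^*f_{i'}$ for a matrix $a$ over $\cO(\mathcal C)$, and $a(y)$ has eigenvalues $\zeta_\sigma$.

 The maps $p_{1*}\circ b^{d+1-r}\bigwedge^r a\circ p_2^*$ form a compact endomorphism of the Koszul complex of $(f_i)$ on $S_k^\dagger$. The only homology of this complex is the finite-dimensional space $S_k^\dagger/(f_i)$, on which the trace is $\omega_y$. The alternating sum of the traces on the terms is $\operatorname{tr}_y(1)\det(1-a(y))$. This proves the claim.

 \emph{Higher order.} Cyclicity of the trace also applies with a first-order operator in place of $f$. Indeed, $p_1$ and $p_2$ are \'etale away from the cusps, and the function $b$ isolating $y$ may be taken to vanish to high order at the cusps. By \eqref{eq:branch}, it follows that
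 \[
  \operatorname{tr}_y(LD)=\zeta_\sigma^{\pm1}\operatorname{tr}_y(DL)
 \]
 for $L=t_\sigma$ and $L=\partial/\partial t_\sigma$ respectively. As $\zeta_\sigma\ne1$, this expresses $\operatorname{tr}_y(LD)$ in terms of $\operatorname{tr}_y([L,D])$. By induction on the total degree in the $t_\sigma$ and $\partial/\partial t_\sigma$, the form $\operatorname{tr}_y$ is determined by $\operatorname{tr}_y(1)$.

 Now let $D_{ii}$ be the coefficient of $t^i$ in $Dt^i$. The sum $\omega_y\sum_iD_{ii}\zeta^i$, read as a rational function of $\zeta$, satisfies the same relations and has the same value at $D=1$. Hence it equals $\operatorname{tr}_y(D)$.

 \emph{The operator $D_s$.} The Rankin--Cohen bracket is covariant under fractional linear changes of variable. So in the coordinates $t$, with $\mathcal E_j$ suitably trivialised, we have $D_sf=\sum_mc_m\,\partial^m(f\,\partial^{j-m}\mathcal E_j)$. Only the coefficient of $t^j$ in $\mathcal E_j$ contributes to the diagonal, and we get $(D_s)_{ii}=\lambda_i\,(\partial^j\mathcal E_j)(0)$. The number $(\partial^j\mathcal E_j)(0)$ is the value of $\delta^j\mathcal E_j$ at $y$ for the Hodge splitting. By (Q2) it equals $(\theta^j\mathcal E_j)(y)=E_s^{[p]}(y)$. The formula now follows from \eqref{eq:formal}.

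 For the last assertion, multiply both sides by $\prod_\sigma(2-k_\sigma)_j$. They become analytic on $U$, and they agree at a Zariski-dense set of weights.
\end{proof}

\section{Analyticity and interpolation on half of the weight space}

Assume (Leo) from now on. We define a meromorphic function on $U\times\cW$ by
\begin{equation}\label{eq:def}
 \LAd(k,s)=\LRS(k,0,s)/L_p(\chi,s).
\end{equation}
To prove Theorems~\ref{thmA} and~\ref{thmB}, we must show that it has the properties listed in Theorem~\ref{thmA}. This section treats $U\times\cW_\chi$.

\subsection{Isolating the family}

Let $k_1\in U$ be a noble weight, and $\ell$ a good prime. Apply \S\ref{sec:families} at the level $\cK$ of \S\ref{sec:fixed}, over a small polydisc $U'$ around $k_1$. We obtain a summand $M'$ whose fibres, at $k_1$ and at large integral weights, are $\Pi_{k,\ell}^{\cK(\ell)}\otimes M_k$.

By Burnside's theorem and Nakayama's lemma, we can choose an $\cO(U')$-linear combination $T$ of Hecke operators away from $\ell$, polynomial in the $U_\pp$, with two properties. It kills the complement of $M'$ in the slope $\le h$ part, and it acts on $M$ by $f\mapsto\eta(f)\ff$. Then $\gamma_\ell TU_p^n$ is a combination of operators $\cT$ as in \S\ref{sec:fixed}, with coefficients independent of $n$. Extending sums over fixed points by linearity, put
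\[
 b_n(k,s)=\sum_{y\text{ over }\cX}\tau_y^{\le h}\,E_s^{[p]}(y)\in\cO(U'\times\cW).
\]

\begin{proposition}\label{prop:limit}
 The sequence $\alpha^{-n}b_n$ converges, uniformly on affinoids, to a function $b_\infty$ satisfying
 \begin{equation}\label{eq:key}
  (1-r_\ell/q_\ell)(1-r_\ell^{-1}/q_\ell)\,b_\infty(k,s)=\tfrac{q_\ell+1}{q_\ell}(1-X_\ell)(1-X_\ell^*)\,\LRS(k,0,s).
 \end{equation}
\end{proposition}

\begin{proof}
 Let $\tilde b_n$ be the same sum with $\tau_y$ in place of $\tau_y^{\le h}$. By Lemma~\ref{lem:fixed}(ii), for large $n$ the $\tilde b_n$ are defined and bounded on $U'^\circ\times\cW(\varrho')$, and $\alpha^{-n}(\tilde b_n-b_n)\to0$ there. By Proposition~\ref{prop:padic},
 \[
  \tilde b_n(k,j+1)=\Tr(\gamma_\ell TU_p^nD_{j+1}).
 \]
 The trace of a compact operator is bounded by its norm, so Lemmas~\ref{lem:cont} and~\ref{lem:bound} apply. As in Proposition~\ref{prop:RS}, $\alpha^{-n}b_n$ converges over $U'^\circ$, and hence over $U'$.

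 Now let $s=j+1$, and let $k$ be a large integral weight. By Proposition~\ref{prop:padic}, the limit is the trace on $M'_k$ of $\gamma_\ell T$ composed with the projection of $D_{j+1}$. Multiply by a translate of $E_s^{[p]}$, project to $\Pi_k$, and take the matrix coefficient given by $(\ff,\eta)$ away from $\ell$. This defines an equivariant map $A$ as in Lemma~\ref{lem:local}, and its spherical eigenvalue is $\LRS(k,0,s)$ by \eqref{eq:RSinterp}.

 Part (i) of that lemma gives \eqref{eq:key} at these points. The factor on the left of \eqref{eq:key} is a polynomial in $r_\ell+r_\ell^{-1}$, so it is analytic in $k$. The identity follows by Zariski density.
\end{proof}

By Theorem~\ref{thm:CM}(ii), on $U'\times\cW_\chi$ we have
\begin{equation}\label{eq:divisible}
 b_n(k,s)=L_p(\chi,s)\sum_O\tau_O^{\le h}\,P_O(s)\,L_p(\chi^{-1}\epsilon_O,1-s).
\end{equation}
Here $O$ runs over the finitely many orbits of fixed points over $\cX$, and $\epsilon_O$ is the character of the CM field of $O$. The sum is analytic, except for a possible simple pole along $s=0$ coming from orbits with $\epsilon_O=\chi$.

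\subsection{Analyticity}

\begin{theorem}\label{thm:analytic}
 The function $\LAd$ is analytic on $U\times\cW_\chi$, except in the CM case of Theorem~\ref{thmA}, where it has at most a simple pole along $s=0$.
\end{theorem}

\begin{proof}
 Let $s_0$ be a zero of $L_p(\chi,\cdot)$. The order of vanishing of $\LRS(k,0,s)$ along $U\times\{s_0\}$ may be computed over any $U'$. We take $k_1$ large.

 Consider the two $p$-adic ray class characters $\ell\mapsto X_\ell(s_0)$ and $\ell\mapsto X_\ell^*(s_0)$. The first is totally odd, so it is non-trivial. The second is trivial only if $\chi=1$ and $s_0=1$, which is a pole of $L_p(\chi,\cdot)$ and not a zero. By Chebotarev's theorem, we may choose $\ell$ with $(1-X_\ell)(1-X_\ell^*)\ne0$ at $s_0$.

 By \eqref{eq:divisible}, each $b_n$ vanishes along $s=s_0$ at least to the order of $L_p(\chi,\cdot)$. The only exception is when $s_0=0$ and some $\epsilon_O$ equals $\chi$, and then the order may be smaller by one. The same bounds hold for $b_\infty$, and so by \eqref{eq:key} for $\LRS(k,0,s)$.

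 It remains to treat $s_0=0$ when $\chi$ cuts out a CM field $K$ by which the family does not have complex multiplication. There is then a good prime $v$, inert in $K$, at which the eigenvalue $a_v\in\cO(U)$ of the Hecke operator $T_v$ is non-zero. Take $\ell\ne v$. By strong multiplicity one at $k_1$, we may choose $T$ so that it does not involve $v$.

 Replace $T$ by $TT_v$. This multiplies the right side of \eqref{eq:key} by $a_v$. Every fixed point now has $\det\gamma$ of odd valuation at $v$, so its CM field is not $K$. Hence $a_v\LAd$ has no pole along $s=0$, and neither does $\LAd$.
\end{proof}

\subsection{Critical values}

\begin{theorem}\label{thm:interp}
 The interpolation formula of Theorem~\ref{thmA} holds for every noble weight $k$ and every integer $s\in\cW_\chi$ with $2\le s\le\kmin-2$.
\end{theorem}

\begin{proof}
 Take $k_1=k$, and any good prime $\ell$. Division by $L_p(\chi,\cdot)$ is continuous on the closed ideal which it generates. So $\alpha^{-n}b_n/L_p(\chi,\cdot)$ converges to $b_\infty/L_p(\chi,\cdot)$ near $(k,s)$, whether or not $L_p(\chi,s)=0$. By \eqref{eq:divisible} and Theorem~\ref{thm:CM}(i), the value of $b_n/L_p(\chi,\cdot)$ at $(k,s)$ is
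 \begin{equation}\label{eq:geom}
  \frac{\prod_\pp(1-X_\pp^*)}{2^d\,L(\chi,s)}\sum_{y\text{ over }\cX}\tau_y^{\le h}\,E_s(y).
 \end{equation}

 For every orbit of fixed points we have $\epsilon_O(\ell)=-1$. By \S\ref{sec:DR}, the number $(1+\chi(\ell)^{-1}q_\ell^s)L(\chi^{-1}\epsilon_O,1-s)$ is therefore $p$-integral. So, by Theorem~\ref{thm:CM}(i), the sums $\sum_{y\in O}E_s(y)$ are bounded uniformly in $O$ and $n$.

 In \eqref{eq:geom}, replace $\tau_y^{\le h}$ by $\tau_y$, and then add the fixed points not over $\cX$. By Lemma~\ref{lem:fixed}, the two errors have absolute values $O(p^{-n(\lfloor h\rfloor+1)})$ and $O(p^{-n(\kmin-1)})$. Since $h<\kmin-1$, both tend to $0$ after division by $\alpha^n$.

 By Proposition~\ref{prop:arch}, the completed sum is the trace of $f\mapsto\gamma_\ell TU_p^n\pr(fE_s)$ on classical cusp forms. After division by $\alpha^n$, only the part of this trace on $M'_k$ survives in the limit. We compute it by applying Lemma~\ref{lem:local}(i) at $\ell$, and Lemma~\ref{lem:local}(ii) at each $\pp$. The result is
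 \[
  \frac{q_\ell+1}{q_\ell}\cdot\frac{(1-X_\ell)(1-X_\ell^*)}{(1-r_\ell/q_\ell)(1-r_\ell^{-1}/q_\ell)}\prod_{\pp\mid p}\frac{(1-r_\pp X_\pp)(1-r_\pp X_\pp^*)}{(1-r_\pp)(1-r_\pp/q_\pp)}\cdot\cR_k(s).
 \]
 The factor at $\ell$ is non-zero because $s\ge2$, and it is the same as the one in \eqref{eq:key}. Cancelling it gives the formula.
\end{proof}

\section{The functional equation and the whole weight space}

\subsection{End of the proofs}

For $w=0$ the coefficients $c_m$ are invariant under $s\mapsto1-s$. By \eqref{eq:EFE} and the construction in Proposition~\ref{prop:RS}, it follows that
\[
 \LRS(\Phi,\chi;k,0,s)=\LRS(\Phi^\vee,\chi^{-1};k,0,1-s).
\]
Dividing by $L_p(\chi,s)=L_p(\chi^{-1},1-s)$ shows that the function \eqref{eq:def} satisfies the identity of Theorem~\ref{thmC}.

The map $s\mapsto1-s$ exchanges the two halves of $\cW$. The substitution $(\Phi,\chi,s)\mapsto(\Phi^\vee,\chi^{-1},1-s)$ exchanges $X_\pp$ with $X_\pp^*$, and by \eqref{eq:EFE} it preserves $\cR_k(s)$. So Theorems~\ref{thm:analytic} and~\ref{thm:interp}, applied to $(\Phi^\vee,\chi^{-1})$, give the assertions of Theorem~\ref{thmA} on the other half. The interpolation points are Zariski-dense in $U\times\cW$, which gives uniqueness. This proves Theorems~\ref{thmA}, \ref{thmB} and~\ref{thmC}.\qed

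\subsection{Elliptic modular forms}\label{sec:Q}

Let $F=\Q$, let $\ff$ be a normalised Coleman family of tame character $\psi$, and take $\chi=\psi$. Choose $\eta$ and $\Phi$ to give, after twisting by $\psi^{-1}$, the linear form and the Eisenstein series of \cite[\S2.2]{Loe}. The periods \eqref{eq:RSinterp} are evaluated there, and their values characterise the geometric $p$-adic $L$-function used in \cite{AL}.

Hence $\LAd$ is the function $L_p^{\mathrm{imp}}(\operatorname{Sym}^2\ff)$ of \cite{AL}, up to an invertible elementary factor and the shift $s\mapsto s+k-1$. That function is therefore analytic outside the exceptional CM case. In the range of Theorem~\ref{thmA}, it interpolates critical values in both halves of the critical strip, with no hypothesis on the conductor of $\psi$ or on the zeros of $L_p(\psi,\cdot)$.

\begin{remark}
 The constant in Theorem~\ref{thmA} can be tested on the discriminant form $\Delta$, with $p=11$, $\chi=1$ and $s=3$. The special values in \cite{Zag} give $\cR_{12}(3)/\zeta(3)=1/7$, and $L_p(1,3)\equiv\zeta(-7)=1/240\pmod{11}$. So the theorems predict that $\LRS(12,0,3)\equiv1/3360\equiv9\pmod{11}$. On the other hand, this value is congruent to the coefficient of $q^{11}$ in $\Delta\cdot\sum_{11\nmid n}n^{-3}\sigma_5(n)q^n$, which is indeed $9$ modulo $11$.
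\end{remark}

\end{document}
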